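\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath,amsthm,bm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Iso}{\mathrm{Iso}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Rig}{\mathcal{R}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\Ana}{\bm{\Sigma}^1_1}
\newcommand{\Coana}{\bm{\Pi}^1_1}

\title[Groups inducing complete orbit equivalence relations]{Polish groups inducing complete orbit equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
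We prove that a Polish group $H$ induces a complete orbit equivalence relation if and only if every Polish group is a quotient of a closed subgroup of $H$. For this it is already enough that $H$ classify all Borel equivalence relations that are classifiable by Polish groups. We also show that if isomorphism on a Borel class of Polish metric structures is as complicated as isometry of Polish metric spaces, then every Polish group is a quotient of a closed subgroup of the automorphism group of a single structure in the class.
\end{abstract}

\maketitle

\section{Introduction}

Given equivalence relations $E$ and $F$ on standard Borel spaces, a Borel reduction of $E$ to $F$ is a Borel map $f$ satisfying
$$x \mathrel{E} x' \iff f(x) \mathrel{F} f(x').$$
When $F$ is the orbit equivalence relation of a Borel action of a Polish group $H$, we say that $E$ is \emph{classifiable by $H$}. Many familiar kinds of invariants correspond to kinds of groups. Compact groups give real numbers as invariants, and the infinite symmetric group $S_\infty$ gives countable structures. At the top lie the \emph{complete} orbit equivalence relations, to which all the others can be reduced. Isometry of Polish metric spaces (\cite{Cl}, \cite{GaKe}), isomorphism of separable C*-algebras (\cite{Sa}), and homeomorphism of compact metric spaces (\cite{Zi}) all have this complexity.

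A basic aim of the theory is to read the complexity of a classification problem off the objects being classified, or off the group that acts. Malicki \cite{Ma} (see \cite{Ma2} for a corrected and more general version) showed that isomorphism of locally compact Polish metric structures is classifiable by $S_\infty$, and hence is far from complete. This leaves open what it takes to reach the top. There is one standard sufficient condition. A Polish group $G$ is \emph{involved} in $H$ if it is a quotient of a closed subgroup of $H$. By a theorem of Mackey and Hjorth, $H$ then classifies everything that $G$ does. So a group involving all Polish groups induces a complete orbit equivalence relation. Sabok \cite{Sa} asked whether a group inducing such a relation must even contain a copy of every Polish group. Ding, Li and Peng \cite{DiLiPe} recently showed that it need not.

In general, the theorem of Mackey and Hjorth has no converse, since a Borel reduction is free to ignore symmetries. For example, $S_\infty$ classifies all actions of the circle, but does not involve it. A converse is known for $G=S_\infty$: it follows from Hjorth's work \cite{Hj01} on the Vaught conjecture for analytic sets that a Polish group classifies graph isomorphism exactly when it involves $S_\infty$. Allison \cite{Al} proved that, for non-archimedean groups, graph isomorphism can be replaced here by equality of countable sets of reals. Laskowski and Ulrich \cite{LaUl} proved that a class of countable structures has a Borel complete expansion exactly when the automorphism group of one of its members involves $S_\infty$.

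In this paper we obtain the converse at the top of the hierarchy. Our main result, Theorem \ref{th:Groups}, says that \emph{a Polish group induces a complete orbit equivalence relation if and only if it involves every Polish group}. Moreover, any other group already fails to classify some \emph{Borel} equivalence relation that a Polish group can classify. The required subgroups are found inside the stabilizer of one point of the given action (Theorem \ref{th:Stabilizers}). Hence, if isomorphism on a Borel class of Polish metric structures is complete, then the automorphism group of some member of the class involves every Polish group (Theorem \ref{th:Classes}). This is an obstruction to completeness that can be checked on one structure at a time. Applied to discrete structures, the argument strengthens the consequence of Hjorth's theorem stated above: a Polish group that classifies all Borel isomorphism relations of countable structures involves $S_\infty$ (Theorem \ref{th:Countable}).

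The proof goes as follows. Let $K$ be the group that we want to find in $H$. We label the points of a rigid metric structure, in a Lipschitz way, with points of a space on which $K$ acts. A reduction to an action of $H$ turns the labeling into a function on $H$, and $H \times K$ acts on such functions. If, for some function, small elements of $K$ can be undone by small elements of $H$, its stabilizer yields the required quotient. If there is no such function, this is witnessed by Borel sets of some rank $\alpha$. We then build, by a highly closed forcing, a rigid structure that these Borel sets mistake for a symmetric one. Producing quotients from generic labelings is an idea used for $S_\infty$ in \cite{BaFrKoLa} and \cite{Al}. The bound on the size of codes in Lemma \ref{le:Stern} is a form of Stern's absoluteness argument \cite{St}; see also \cite{Hj98} and \cite{LaZa}.

\section{Notation and basic facts}

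For a Polish space $Z$, $F(Z)$ is the standard Borel space of its closed subsets. The quantifiers $\forall^*$ and $\exists^*$ mean ``for comeager many'' and ``for non-meager many''. A \emph{Borel $H$-space} is a standard Borel space $Y$ with a Borel action of a Polish group $H$. We denote the orbit equivalence relation by $E^Y_H$, and the stabilizer of $y$ by $H_y$. Stabilizers are closed by \cite[9.17]{Ke}. Isometry groups carry the topology of pointwise convergence, and $\UU$ is the Urysohn space.

Thus $G$ is involved in $H$ if some closed subgroup of $H$ admits a continuous homomorphism onto $G$. This relation is transitive. We use three standard facts.
\begin{itemize}
\item If $G$ is involved in $H$, then every equivalence relation classifiable by $G$ is classifiable by $H$ (\cite[Theorem 2.3.5]{BeKe} for closed subgroups; actions of quotients lift).
\item Every Borel $H$-space has an equivariant Borel embedding into $F(H)^\NN$, on which $H$ acts by left translation (\cite[Theorem 2.6.1]{BeKe}).
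\item Every Polish group is isomorphic to a closed subgroup of $\Iso(\UU)$ (\cite{Us}).
\end{itemize}
In particular, the action of $\Iso(\UU)$ on $F(\Iso(\UU))^\NN$ induces a complete orbit equivalence relation. We call an equivalence relation \emph{complete} if it is Borel bireducible with this one, and \emph{classifiable} if it is classifiable by some Polish group.

Polish metric structures are coded as in \cite{BeDoNiTs} and \cite{Ma}. A signature $L$ is countable and relational, and it prescribes a bound and a modulus of continuity for each predicate. For a Polish metric structure $M$, let $D(M)$ be the set of sequences all of whose tails are dense in $M$. It is a dense $G_\delta$ subset of $M^\NN$. For $z \in D(M)$, the code $\pi_M(z)$ lists the values of the metric and the predicates on tuples from $z$. Such codes form the Polish space $\Mod(L)$, and the maps $\pi_M$ are continuous. A \emph{Borel class} is an isomorphism-invariant Borel subset of $\Mod(L)$.

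The following is the usual reduction of isomorphism to an action of $\Iso(\UU)$ (\cite[Chapter 2]{GaKe}, \cite{ElFaPaRoToTo}). We recall it in order to keep track of stabilizers.

\begin{lemma}
\label{le:Katetov}
For every signature $L$, there are a Borel $\Iso(\UU)$-space $Y$ and a Borel reduction $\iota:\Mod(L) \to Y$ of isomorphism to $E^Y_{\Iso(\UU)}$ such that the stabilizer of $\iota(M)$ is isomorphic to $\Aut(M)$ for every $M$.
\end{lemma}

\begin{proof}
Put $M_0=M$, and let $M_{n+1} \supseteq M_n$ be the completion of the space of finitely supported Kat\v{e}tov functions on $M_n$. The completion of $\bigcup_n M_n$ is isometric to $\UU$, and, by the cited works, the identification can be made in a Borel way. Let $\iota(M)$ list the closed sets $M_n \subseteq \UU$ and the graphs of the predicates of $M$, which are closed subsets of the spaces $\UU^j \times \RR$. Every isomorphism $M \to N$ extends to an isometry of $\UU$ that maps each $M_n$ onto $N_n$. The extension is unique, because a point of $M_{n+1}$ is determined by its distances to $M_n$. So $\iota$ is a reduction, and restriction to $M$ is a continuous bijective homomorphism from the stabilizer of $\iota(M)$ onto $\Aut(M)$. As both groups are Polish, it is an isomorphism.
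\end{proof}

Let $\sigma\Ana$ be the $\sigma$-algebra generated by analytic sets. Its members have the Baire property, and it is closed under Borel preimages. It is also closed under the quantifiers $\exists^* g \in V$, for $V$ open in a Polish space. For analytic sets this is \cite[29.22]{Ke}, and the general case follows by the usual induction on unions and complements. By the Jankov--von Neumann theorem \cite[18.1]{Ke}, every analytic relation has a $\sigma\Ana$-measurable uniformization.

A property $\Phi$ of subsets of a Polish space $Z$ is \emph{$\Coana$ on $\Ana$} if $\{t: \Phi(A_t)\}$ is coanalytic for every Polish space $T$ and analytic $A \subseteq T \times Z$. The first reflection theorem (the dual form of \cite[35.10]{Ke}) says that every analytic set with such a property is contained in a Borel set with the same property.

Finally, a \emph{model} is a countable transitive model of a fixed finite fragment of ZFC, large enough for the arguments below. Every real belongs to a model. By Mostowski's absoluteness theorem, membership in a $\sigma\Ana$ set is computed correctly in every model containing a code for that set. The levels of the cumulative hierarchy are denoted by $\VV_\alpha$.

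\section{Anchored sets}

In this section and the next one, we fix the following objects.
\begin{itemize}
\item A Polish group $H$. We write $\|h\|$ for the distance from $h$ to $1$ in a compatible left-invariant metric bounded by $1$.
\item A Borel $H$-space $Y$, and an invariant analytic set $Y_0 \subseteq Y$.
\item A set $\Delta$, which is either $[0,1]$ or $\{0,1\}$, and a Polish metric space $(X,d_X)$ with at least two points and with all distances in $\Delta$.
\item A closed subgroup $K$ of $\Iso(X)$ that fixes a point $* \in X$.
\item A countable dense subgroup $K_0$ of $K$, and a countable dense $K_0$-invariant set $X_0 \subseteq X$ containing $*$.
\end{itemize}
The group $K$ acts on $X^\NN$ coordinatewise. Put
\[ W=Y \times F(H \times X^\NN). \]
This is a Borel $(H \times K)$-space under the action
\[ (h,k)(y,\Gamma)=(hy,\{(hg,ku): (g,u) \in \Gamma\}). \]
We write $hw$ for $(h,1)w$, and $kw$ for $(1,k)w$. Define
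\[ \rho(w,w')=\inf \big( \{\|h\|: h \in H,\ hw=w'\} \cup \{1\} \big). \]
Then $\rho$ is a $K$-invariant pseudometric on $W$, and the sets $\{\rho<r\}$ are analytic. Every $H$-orbit is $\rho$-separable, because $\rho(hw,h'w) \leq \|h'h^{-1}\|$.

We say that $w=(y,\Gamma)$ is \emph{anchored} if $y \in Y_0$, and there is $(g,u) \in \Gamma$ such that
\begin{itemize}
\item the sequence $u$ is dense in $X$,
\item whenever $(g_n,u_n) \in \Gamma$ and $g_n \to g$, we have $u_n \to u$.
\end{itemize}
The second condition says that for every $j$ there is a basic neighborhood $V$ of $g$ such that $\Gamma$ misses $V \times \{u': \mathrm{dist}(u,u')>2^{-j}\}$. It is Borel in $(\Gamma,g,u)$, so the set of anchored points is analytic.

\begin{lemma}
\label{le:Quotient}
Suppose that $w=(y,\Gamma)$ is anchored, and that $\rho(w,kw) \to 0$ as $k \to 1$ in $K_0$. Then $H_y$ involves an open subgroup of $K$.
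\end{lemma}

\begin{proof}
Let $R$ be the stabilizer of $w$ in $H \times K$, and let $(g,u)$ witness that $w$ is anchored. Suppose that $(h_n,k_n) \in R$ and $h_n \to 1$. Since $(h_ng,k_nu) \in \Gamma$, we get $k_nu \to u$, and, by the density of $u$, $k_n \to 1$. So the projection $R \to H$ is an embedding of topological groups. Its range is a Polish, hence closed, subgroup of $H_y$. It remains to show that the projection $\theta: R \to K$ has open range.

If $hw=kw$, then $(h^{-1},k) \in R$. By the assumption, for every neighborhood $V$ of the identity in $R$, the set $\theta[V]$ contains all elements of $K_0$ that are sufficiently close to $1$. Therefore $\theta$ maps non-empty open sets to somewhere dense sets. It follows that preimages of closed nowhere dense sets are nowhere dense, and so $\theta[R]$ is non-meager. Being an analytic subgroup, it is open by Pettis' theorem \cite[9.9]{Ke}.
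\end{proof}

\begin{lemma}
\label{le:Reflection}
Suppose that no $H_y$, $y \in Y_0$, involves an open subgroup of $K$. Then there are Borel sets $C_m \subseteq W^2$, $m \in \NN$, such that $\{\rho<2^{-m}\} \subseteq C_m$, and the following holds. For every anchored $w$ there is $m$ such that every neighborhood of $1$ in $K$ contains an element $k \in K_0$ for which there are no $v,v' \in W$ with
\begin{equation}
\label{eq:Triangle}
(v,w) \in C_m, \qquad (v,v') \in C_m, \qquad \rho(v',kw)<2^{-m}.
\end{equation}
\end{lemma}

\begin{proof}
Regard the sequence $(C_m)$ as a subset of $\NN \times W^2$. The last sentence of the lemma states a property of this set that is $\Coana$ on $\Ana$. By the first reflection theorem, it suffices to verify it for the analytic sets $C_m=\{\rho<2^{-m}\}$. Let $w$ be anchored. By Lemma \ref{le:Quotient}, there is $m$ such that every neighborhood of $1$ contains some $k \in K_0$ with $\rho(w,kw) \geq 3 \cdot 2^{-m}$. For such $k$, \eqref{eq:Triangle} contradicts the triangle inequality.
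\end{proof}

From now on, we identify $W$ with $2^\NN$ by a Borel isomorphism. We will need descriptions of subsets of $2^\NN$ that are indexed by arbitrary sets. A \emph{code} $c$, and the set $[c] \subseteq 2^\NN$ that it describes, are defined by recursion:
\begin{itemize}
\item for $s \in 2^{<\NN}$, $\langle 0,s\rangle$ is a code for the cylinder $[s]$,
\item if $c$ is a code, then $\langle 1,c\rangle$ is a code for $2^\NN \setminus [c]$,
\item if $a$ is a set of codes, then $\langle 2,a\rangle$ is a code for $\bigcap_{c \in a}[c]$.
\end{itemize}
The relation $v \in [c]$ is absolute for models. The point of the next lemma is that the ordinal $\beta(C)$ does not depend on $Q$, which may be very large from the point of view of $\mathfrak{N}$.

\begin{lemma}
\label{le:Stern}
For every Borel $C \subseteq W^2$ there are an ordinal $\beta(C)<\omega_1$ and a real $r(C)$ with the following property. Let $\mathfrak{N}$ be a model containing $r(C)$, let $D$ be a Polish space, and let $w:D \to W$ be Baire measurable. Let $(Q,\leq) \in \mathfrak{N}$ be a partial order, and let $O_q \subseteq D$, $q \in Q$, be non-empty open sets such that
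\begin{enumerate}
\item $q' \leq q$ implies $O_{q'} \subseteq O_q$,
\item every non-empty open subset of $O_q$ contains $O_{q'}$ for some $q' \leq q$,
\item the set $\{(q,s): \forall^* z \in O_q \ w(z) \in [s]\}$ belongs to $\mathfrak{N}$.
\end{enumerate}
Then, for every $q \in Q$, the set
\[ C^q=\{v \in W: \forall^* z \in O_q \ (w(z),v) \in C\} \]
has a code in $\VV_{\beta(C)} \cap \mathfrak{N}$.
\end{lemma}

\begin{proof}
Let $r(C)$ describe a construction of $C$ from the rectangles $[s] \times [t]$ by complements and countable intersections. We define a limit ordinal $\beta(C)$, and, inside $\mathfrak{N}$, a function $q \mapsto c(C,q)$, by recursion on this construction.

If $C=[s] \times [t]$, then $C^q$ is $[t]$ or $\emptyset$, and (3) tells which. We put $\beta(C)=\omega$.

If $C=\bigcap_n C_n$, then $C^q=\bigcap_n C_n^q$. We put $\beta(C)=\sup_n \beta(C_n)+\omega$, and
\[ c(C,q)=\langle 2,\{c(C_n,q): n \in \NN\}\rangle. \]

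If $C$ is the complement of $C'$, then (1), (2) and the Baire property give $C^q=\bigcap_{q' \leq q}(W \setminus (C')^{q'})$. We put $\beta(C)=\beta(C')+\omega$, and
\[ c(C,q)=\langle 2,\{\langle 1,c(C',q')\rangle: q' \leq q\}\rangle. \]
The set in braces is a subset of $\VV_{\beta(C')}$, so $c(C,q) \in \VV_{\beta(C)}$.
\end{proof}

\section{Rigid structures}

Consider the signature with a unary predicate $I$, and binary predicates $E$ and $\ell$, all $1$-Lipschitz and with values in $[0,1]$. For $\omega \leq \alpha<\omega_1$, let $\Rig^\Delta_\alpha$ be the class of all structures $N$ of the following form.
\begin{itemize}
\item The predicate $I$ is the characteristic function of an infinite set, also denoted by $I$, whose points are at distance $1$ from all other points of $N$. We put $Z=N \setminus I$.
\item The predicate $E$ is the characteristic function of a relation on $I$, and $(I,E)$ is isomorphic to a transitive subset of $(\VV_{\alpha+1},\in)$.
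\item The predicate $\ell$ takes values in $\Delta$, it vanishes outside $Z \times I$, and
\begin{equation}
\label{eq:Sup}
d(a,b)=\sup_{i \in I}|\ell(a,i)-\ell(b,i)| \quad \mbox{ for all } a,b \in Z.
\end{equation}
\end{itemize}
This is a Borel class: the second condition says that $E$ is extensional and well-founded of rank at most $\alpha+1$, and the other ones can be checked on a dense sequence. Its members are rigid. Indeed, an automorphism fixes $I$ pointwise, because transitive sets are rigid, and then it fixes $Z$ pointwise by \eqref{eq:Sup}.

An isomorphism $\theta$ between two coded structures is determined by the matrix of distances $d(\theta(i),j)$, $i,j \in \NN$, and it is a Borel condition for a matrix to describe an isomorphism. On $\Rig^\Delta_\alpha$ there is at most one such matrix for every pair of codes. By the Lusin--Souslin theorem \cite[15.1]{Ke}, isomorphism on $\Rig^\Delta_\alpha$ is Borel, and the isomorphism depends on the pair of codes in a Borel way.

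A \emph{labeling} of $N$ is a $1$-Lipschitz map $\varphi:N \to X$. A labeled structure $(N,\varphi)$ is coded by the pairs $(\pi_N(z),\varphi \circ z)$, $z \in D(N)$. Let $\mathcal{L}_\alpha \subseteq \Rig^\Delta_\alpha \times X^\NN$ be the Borel set of all such pairs. For $(\xi,u) \in \mathcal{L}_\alpha$ and $\xi' \cong \xi$, let $\tau(\xi,u,\xi')$ be the unique $u'$ such that $(\xi,u)$ and $(\xi',u')$ code isomorphic labeled structures. By the previous paragraph, $\tau$ is Borel.

\begin{lemma}
\label{le:Lambda}
Let $f:\Rig^\Delta_\alpha \to Y_0$ be a Borel reduction of isomorphism to $E^Y_H$. There is a $\sigma\Ana$-measurable map $\Lambda:\mathcal{L}_\alpha \to W$ such that
\begin{enumerate}
\item codes of isomorphic labeled structures are mapped to the same $H$-orbit,
\item $\Lambda(\xi,ku)=k\Lambda(\xi,u)$ for $k \in K$,
\item $\Lambda(\xi,u)$ is anchored whenever $u$ is dense in $X$.
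\end{enumerate}
\end{lemma}

\begin{proof}
By the Jankov--von Neumann theorem, there is a $\sigma\Ana$-measurable map $s$ from the $H$-saturation of the range of $f$ to $\Rig^\Delta_\alpha$ such that $f(s(y))$ is in the orbit of $y$. As $f$ is a reduction, $s(g^{-1}f(\xi)) \cong \xi$ for all $g \in H$. So we can define $\psi_{\xi,u}:H \to X^\NN$ by
\[ \psi_{\xi,u}(g)=\tau\big(\xi,u,s(g^{-1}f(\xi))\big). \]
This is a $\sigma\Ana$-measurable function of $(\xi,u,g)$. In particular, $\psi_{\xi,u}$ is continuous on a comeager set $\Omega \subseteq H$. Let $\Gamma(\xi,u)$ be the closure of the graph of its restriction to $\Omega$. For open $V \subseteq H$ and $U \subseteq X^\NN$,
\[ \Gamma(\xi,u) \cap (V \times U) \neq \emptyset \iff \exists^* g \in V \ (\psi_{\xi,u}(g) \in U). \]
Hence $\Gamma(\xi,u)$ does not depend on $\Omega$, and the map
\[ \Lambda(\xi,u)=(f(\xi),\Gamma(\xi,u)) \]
is $\sigma\Ana$-measurable.

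Suppose that $(\xi,u)$ and $(\xi',u')$ code isomorphic labeled structures, and choose $h$ with $f(\xi')=hf(\xi)$. Then $\tau(\xi,u,\cdot)=\tau(\xi',u',\cdot)$, so $\psi_{\xi',u'}(hg)=\psi_{\xi,u}(g)$ for all $g$. Thus $\Lambda(\xi',u')=h\Lambda(\xi,u)$, which proves (1). Item (2) holds because $\psi_{\xi,ku}=k\psi_{\xi,u}$. Finally, if $u$ is dense in $X$, then so is every $\psi_{\xi,u}(g)$, and $(g,\psi_{\xi,u}(g))$ witnesses (3) for any $g \in \Omega$.
\end{proof}

\paragraph{\textbf{Generic labeled structures}}
Fix $\alpha$, a map $\Lambda$ as in Lemma \ref{le:Lambda}, and a model $\MM$. We assume that $\MM$ contains a real coding $\alpha$, the metric space $X_0$ with the action of $K_0$, and codes for the $\sigma\Ana$ sets $\Lambda^{-1}([s])$, $s \in 2^{<\NN}$. Points of $X$ are represented in models by their distances to the points of $X_0$.

Working in $\MM$, let $\lambda=|\VV_\alpha|$, let $I=\VV_{\alpha+1}$, and let $J$ be a set of cardinality $\lambda^+$ disjoint from $I$. Let $\PP$ consist of all $p=(A_p,B_p,d_p,\ell_p,\varphi_p)$ such that
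\begin{itemize}
\item $A_p \subseteq J$ and $B_p \subseteq I$ have cardinality at most $\lambda$,
\item $d_p$ is a pseudometric on $A_p$ with values in $\Delta$,
\item $\ell_p:A_p \times B_p \to \Delta$ is $1$-Lipschitz in the first variable,
\item $\varphi_p:A_p \to X_0$ is $1$-Lipschitz.
\end{itemize}
We put $p' \leq p$ if all components of $p'$ extend those of $p$. In $\MM$, the union of a decreasing sequence of at most $\lambda$ conditions is a condition. So $\PP$ adds no subsets to sets of cardinality at most $\lambda$, and, for every $\MM$-generic filter $\GG \subseteq \PP$,
\begin{equation}
\label{eq:NoNewSets}
\VV_\alpha \cap \MM[\GG]=\VV_\alpha \cap \MM.
\end{equation}

Both $I$ and $J$ have cardinality greater than $\lambda$ in $\MM$, so no condition exhausts them. Any unused point of $J$ can be added to $A_p$ at distance $1$ from the other points, and with any label from $X_0$. Any unused $i \in I$ can be added to $B_p$ with $\ell(\cdot,i)=0$, or with $\ell(\cdot,i)=d_p(a,\cdot)$ for a given $a \in A_p$. Therefore a generic filter $\GG$ yields a pseudometric $d$ on $J$, a function $\ell:J \times I \to \Delta$ satisfying \eqref{eq:Sup}, and a $1$-Lipschitz surjection $\varphi:J \to X_0$.

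Place every point of $I$ at distance $1$ from all other points of $J \cup I$, give it the label $*$, and interpret $E$ as the membership relation on $I$. Outside the model, $J \cup I$ is countable. Identifying points at distance $0$ and completing, we obtain a structure $N_\GG \in \Rig^\Delta_\alpha$, and a labeling $\varphi_\GG$ with dense range. For $z \in D(N_\GG)$, put
\[ w_\GG(z)=\Lambda(\pi_{N_\GG}(z),\varphi_\GG \circ z). \]
The map $w_\GG$ is Baire measurable. By Lemma \ref{le:Lambda}, its values are anchored, and they lie in a single $H$-orbit.

Let $Q \in \MM$ be the set of all pairs $q=(\bar{a},r)$, where $\bar{a}$ is a non-empty finite tuple in $J \cup I$, and $r \in \QQ^+$. Put
\[ O^\GG_q=\{z \in D(N_\GG): d(z_i,a_i)<r \mbox{ for all } i<|\bar{a}|\}. \]
Declare that $(\bar{a}',r')<(\bar{a},r)$ if $|\bar{a}'| \geq |\bar{a}|$, and $d(a'_i,a_i)+r'<r$ for all $i<|\bar{a}|$. This order belongs to $\MM[\GG]$, and it satisfies (1) and (2) of Lemma \ref{le:Stern}.

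\begin{lemma}
\label{le:Definable}
There is a formula $\Theta$, with parameters in $\MM$, such that for every generic $\GG$, every $q \in Q$, and every code $c \in \MM[\GG]$,
\[ \MM[\GG] \models \Theta(\GG,q,c) \iff \forall^* z \in O^\GG_q \ (w_\GG(z) \in [c]). \]
\end{lemma}

\begin{proof}
For $z \in D(N_\GG)$, the set $g_z=\{q: z \in O^\GG_q\}$ is a filter on $Q$. If $\mathcal{D} \subseteq Q$ is dense, then $\bigcup_{q \in \mathcal{D}}O^\GG_q$ is open and dense. So $g_z$ is $\MM[\GG]$-generic for comeager many $z$.

The pair $(\pi_{N_\GG}(z),\varphi_\GG \circ z)$ is computed from $\GG$ and $g_z$ by taking limits. For instance, $d(z_i,z_j)$ is the limit of $d(a_i,a_j)$ along $(\bar{a},r) \in g_z$. The model $\MM[\GG][g_z]$ decides correctly whether this pair belongs to $\Lambda^{-1}([s])$. Hence there is a $Q$-name $\dot{w} \in \MM[\GG]$, defined uniformly from $\GG$, whose value is $w_\GG(z)$ whenever $g_z$ is generic.

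Let $\Theta$ say that $q$ forces $\dot{w} \in [c]$. If it holds, then $w_\GG(z) \in [c]$ for all $z \in O^\GG_q$ with $g_z$ generic. If it fails, then some $q' \leq q$ forces $\dot{w} \notin [c]$, and so $w_\GG(z) \notin [c]$ for comeager many $z \in O^\GG_{q'}$.
\end{proof}

The next lemma is where the metric is used. It says that the effect of $k \in K_0$ on the labels can be hidden from any one condition. The price is moving finitely many given points by no more than $k$ moves their labels.

\begin{lemma}
\label{le:Twist}
Let $\GG$ be generic, $p \in \GG$, $k \in K_0$, and let $F \subseteq A_p$ be finite. There are a generic filter $\GG'$ containing $p$, and an isomorphism $\sigma:N_{\GG'} \to N_\GG$, induced by a permutation of $J$ and the identity on $I$, such that
\[ \varphi_{\GG'}=k \circ \varphi_\GG \circ \sigma, \]
and, in $N_\GG$,
\[ d(a,\sigma a) \leq d_X(\varphi_\GG(a),k\varphi_\GG(a)) \quad \mbox{ for all } a \in F. \]
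\end{lemma}

\begin{proof}
Work in $\MM$. Let $p_1=(A,B,d,\ell,\varphi) \leq p$, and choose an involution $\sigma$ of $J$ with $\sigma[A] \cap A=\emptyset$. For $e \in F$, put
\[ \delta_e=d_X(\varphi(e),k^{-1}\varphi(e))=d_X(\varphi(e),k\varphi(e)). \]
Extend $p_1$ to $A \cup \sigma[A]$ by putting, for $a,b \in A$ and $i \in B$,
\[ d(\sigma a,\sigma b)=d(a,b), \qquad \ell(\sigma a,i)=\ell(a,i), \qquad \varphi(\sigma a)=k^{-1}\varphi(a), \]
\[ d(a,\sigma b)=\min\big(\{1\} \cup \{d(a,e)+\delta_e+d(e,b): e \in F\}\big). \]

Let us check that this defines a condition $p_2$. The function $d$ is the path pseudometric, truncated at $1$, on two copies of $A$ in which each $e \in F$ is joined to $\sigma e$ by an edge of length $\delta_e$. Indeed, projecting a part of a path to one of the copies does not increase its length, so nothing is gained by crossing more than once. The values of $d$ lie in $\Delta$. Since $d(a,\sigma b) \geq d(a,b)$, the function $\ell$ is $1$-Lipschitz. So is $\varphi$, because $d_X \leq 1$, and, for $e \in F$,
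\[ d_X(\varphi(a),k^{-1}\varphi(b)) \leq d(a,e)+\delta_e+d(e,b). \]
Also, $d(e,\sigma e) \leq \delta_e$ for $e \in F$.

The conditions $p_2$ obtained in this way are dense below $p$, so one of them belongs to $\GG$. Fix it, together with its $\sigma$. Let $T \in \MM$ be the automorphism of $\PP$ that renames the points of a condition according to $\sigma$, and applies $k$ to all labels. Then $\GG'=T[\GG]$ is generic. Since $T(p_2) \leq p_1 \leq p$, it contains $p$. The required properties follow from the definition of $T$.
\end{proof}

\begin{proposition}
\label{pr:Main}
Suppose that, for every infinite $\alpha<\omega_1$, there is a Borel reduction of isomorphism on $\Rig^\Delta_\alpha$ to $E^Y_H$ with values in $Y_0$. Then there is $y \in Y_0$ such that $H_y$ involves an open subgroup of $K$.
\end{proposition}

\begin{proof}
Suppose not. We make our choices in the following order. Let $C_m$, $m \in \NN$, be given by Lemma \ref{le:Reflection}, and let $\alpha=\sup_m \beta(C_m)$, with $\beta(C_m)$ as in Lemma \ref{le:Stern}. Take a reduction $f$ for this $\alpha$, and the map $\Lambda$ given by Lemma \ref{le:Lambda}. Choose a model $\MM$ as above that also contains the reals $r(C_m)$. Finally, fix a generic filter $\GG$. We drop $\GG$ from the notation $N_\GG$, $\varphi_\GG$, $w_\GG$ and $O^\GG_q$.

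The values of $w$ lie in one $H$-orbit, which is $\rho$-separable. Preimages of $\rho$-balls under $w$ have the Baire property, since the balls are analytic. Hence $w$ is $\rho$-continuous on a comeager set $\Omega \subseteq D(N)$. Fix $z^* \in \Omega$, and put $w^*=w(z^*)$. This point is anchored, so we can fix $m$ given for it by Lemma \ref{le:Reflection}. By continuity, there is $q=(\bar{a},r) \in Q$ such that $z^* \in O_q$, and
\begin{equation}
\label{eq:Small}
\rho(w(z),w(z'))<2^{-m} \quad \mbox{ for all } z,z' \in \Omega \cap O_{(\bar{a},2r)}.
\end{equation}
Put
\[ S=\{v \in W: \forall^* z \in O_q \ (w(z),v) \in C_m\}. \]
By \eqref{eq:Small}, $w(z) \in S$ for all $z \in \Omega \cap O_q$. In particular, $w^* \in S$.

Lemma \ref{le:Definable} shows that condition (3) of Lemma \ref{le:Stern} holds for $\mathfrak{N}=\MM[\GG]$. So $S=[c]$ for a code $c \in \VV_\alpha \cap \MM[\GG]$. By \eqref{eq:NoNewSets}, $c \in \MM$. The statement $\Theta(\GG,q,c)$ holds in $\MM[\GG]$, and all its parameters other than $\GG$ belong to $\MM$. Hence it is forced by some $p \in \GG$. We can assume that $A_p$ contains the set $F$ of those entries of $\bar{a}$ that lie in $J$.

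Consider the following neighborhood of $1$ in $K$:
\[ U=\{k \in K: d_X(\varphi(a),k\varphi(a))<r \mbox{ for all } a \in F\}. \]
Let $k \in K_0 \cap U$ be arbitrary, and let $\GG'$ and $\sigma$ be given by Lemma \ref{le:Twist}. Since $p \in \GG'$, Lemma \ref{le:Definable} gives
\[ \forall^* z \in O^{\GG'}_q \ (w_{\GG'}(z) \in S). \]
The map $z \mapsto \sigma \circ z$ is a homeomorphism of $O^{\GG'}_q$ onto $O_{(\sigma\bar{a},r)}$, and the latter set is contained in $O_{(\bar{a},2r)}$, because $k \in U$. Moreover, by Lemma \ref{le:Lambda}(2),
\[ w_{\GG'}(z)=\Lambda\big(\pi_N(\sigma \circ z),k(\varphi \circ \sigma \circ z)\big)=kw(\sigma \circ z). \]
Therefore there is $z' \in \Omega \cap O_{(\bar{a},2r)}$ such that the point $v'=kw(z')$ belongs to $S$. By \eqref{eq:Small},
\[ \rho(v',kw^*)=\rho(w(z'),w^*)<2^{-m}. \]
Both $w^*$ and $v'$ belong to $S$, so there is $z \in O_q$ such that $v=w(z)$ satisfies $(v,w^*) \in C_m$ and $(v,v') \in C_m$. Thus \eqref{eq:Triangle} has a solution for $w^*$ and every $k \in K_0 \cap U$. This contradicts the choice of $m$.
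\end{proof}

\section{Complete equivalence relations and countable structures}

\paragraph{\textbf{Complete equivalence relations}}
We begin with the form of the result that locates the required subgroups.

\begin{theorem}
\label{th:Stabilizers}
Let $H$ be a Polish group, let $Y$ be a Borel $H$-space, and let $Y_0 \subseteq Y$ be invariant and analytic. Suppose that every classifiable Borel equivalence relation has a Borel reduction to $E^Y_H$ with values in $Y_0$. Then there is $y \in Y_0$ such that $H_y$ involves every Polish group.
\end{theorem}

\begin{proof}
Put $\Delta=[0,1]$, and $K=\Iso(\UU)^\NN$. Let $X$ be the completion of $K$ in a compatible left-invariant metric bounded by $1$, together with a new point $*$ at distance $1$ from all other points. Acting by left translations and fixing $*$, the group $K$ is a closed subgroup of $\Iso(X)$.

Isomorphism on each $\Rig^\Delta_\alpha$ is Borel, and it is classifiable by Lemma \ref{le:Katetov}. By Proposition \ref{pr:Main}, some $H_y$, $y \in Y_0$, involves an open subgroup of $K$. Every such subgroup contains one of the factors $\Iso(\UU)$, and hence a closed copy of every Polish group.
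\end{proof}

\begin{theorem}
\label{th:Groups}
The following are equivalent for a Polish group $H$:
\begin{enumerate}
\item $H$ induces a complete orbit equivalence relation,
\item every classifiable Borel equivalence relation is classifiable by $H$,
\item every Polish group is a quotient of a closed subgroup of $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly, (1) implies (2). If (2) holds, then Theorem \ref{th:Stabilizers} applies to $Y=Y_0=F(H)^\NN$, and it yields (3). If (3) holds, then $H$ involves $\Iso(\UU)$, so it classifies a complete equivalence relation, and (1) follows.
\end{proof}

So a completeness theorem for a classification problem is also a structure theorem for the group that acts. Here is an example.

\begin{corollary}
Every Polish group is a quotient of a closed subgroup of the automorphism group of the Cuntz algebra $\mathcal{O}_2$.
\end{corollary}

\begin{proof}
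Affine homeomorphism of metrizable Choquet simplices is complete by \cite{Sa}, and it is classifiable by $\Aut(\mathcal{O}_2)$ by \cite{FaToTo}.
\end{proof}

\paragraph{\textbf{Classes of metric structures}}
For a signature $L$, let $L^+$ be obtained by adding countably many $1$-Lipschitz $[0,1]$-valued predicates of each arity. For a Borel class $\mathcal{C} \subseteq \Mod(L)$, let $\mathcal{C}^+ \subseteq \Mod(L^+)$ be the class of all expansions of members of $\mathcal{C}$. The equivalence of (2) and (3) below is the counterpart, for metric structures, of the theorem of Laskowski and Ulrich \cite{LaUl}.

\begin{theorem}
\label{th:Classes}
Let $\mathcal{C}$ be a Borel class of Polish metric structures. Consider the following statements:
\begin{enumerate}
\item every classifiable Borel equivalence relation is Borel reducible to isomorphism on $\mathcal{C}$,
\item there is $M \in \mathcal{C}$ such that $\Aut(M)$ involves every Polish group,
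\item isomorphism on $\mathcal{C}^+$ is complete.
\end{enumerate}
Then $(1) \Rightarrow (2) \Leftrightarrow (3)$. In particular, (2) holds whenever isomorphism on $\mathcal{C}$ is complete.
\end{theorem}

\begin{proof}
Assume (1), and let $\iota$ and $Y$ be as in Lemma \ref{le:Katetov}. Apply Theorem \ref{th:Stabilizers} to the saturation $Y_0$ of $\iota[\mathcal{C}]$. The stabilizer of any point of $Y_0$ is isomorphic to $\Aut(M)$ for some $M \in \mathcal{C}$, so (2) follows. The same implication, applied to $\mathcal{C}^+$, shows that (3) implies (2), because the automorphism group of an expansion of $M$ is a closed subgroup of $\Aut(M)$.

Assume (2). Put $G=\Aut(M)$, and fix $(a_i) \in D(M)$. To a sequence $(F_j) \in F(G)^\NN$, assign the expansion of $M$ by the predicates
\[ P_{j,n}(x_0,\ldots,x_n)=\inf\big(\{1\} \cup \{\max_{i \leq n}d(x_i,ga_i): g \in F_j\}\big). \]
This assignment is Borel and $G$-equivariant. It is injective, since $g \in F_j$ if and only if $P_{j,n}(ga_0,\ldots,ga_n)=0$ for all $n$. So it reduces the orbit equivalence relation on $F(G)^\NN$, which is complete by (2), to isomorphism on $\mathcal{C}^+$. Together with Lemma \ref{le:Katetov}, this gives (3).
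\end{proof}

For instance, suppose that the automorphism group of each member of $\mathcal{C}$ either is non-archimedean, or has a complete left-invariant metric. Both properties pass to closed subgroups and quotients (see \cite[Chapter 2]{Gao}), and $\Iso(\UU)$ has neither of them. So isometry of Polish metric spaces is not Borel reducible to isomorphism on $\mathcal{C}$.

\medskip
\paragraph{\textbf{Countable structures}}
The choice $\Delta=\{0,1\}$ gives the corresponding statement for $S_\infty$. The equivalence of (1) and (3) below follows from \cite{Hj01}. What we add is that Borel relations suffice.

\begin{theorem}
\label{th:Countable}
The following are equivalent for a Polish group $H$:
\begin{enumerate}
\item isomorphism of countable graphs is classifiable by $H$,
\item every Borel isomorphism relation on a Borel class of countable structures is classifiable by $H$,
\item $H$ involves $S_\infty$.
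\end{enumerate}
\end{theorem}

\begin{proof}
The implications $(3) \Rightarrow (1) \Rightarrow (2)$ are standard. Assume (2), and put $\Delta=\{0,1\}$. Members of $\Rig^\Delta_\alpha$ are countably infinite discrete structures with $\{0,1\}$-valued predicates. Deleting repetitions from the distinguished sequences reduces isomorphism on $\Rig^\Delta_\alpha$ to isomorphism on a Borel class of rigid structures with universe $\NN$. The latter relation is Borel, so it is classifiable by $H$.

Apply Proposition \ref{pr:Main} with $Y=Y_0=F(H)^\NN$, with $X=\NN \cup \{*\}$ carrying the discrete metric, and with $K=S_\infty$. It shows that $H$ involves an open subgroup of $S_\infty$, and every such subgroup contains a closed copy of $S_\infty$.
\end{proof}

\end{document}
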